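\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
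\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\title{A KAM theorem for the NLS on flat tori\\ without T\"oplitz conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an abstract KAM theorem for Hamiltonians of Schr\"odinger type in any space dimension. It assumes no T\"oplitz property, no conservation of momentum and no Melnikov condition on differences of normal frequencies. The tori are analytic, reducible and linearly stable. We apply it to the nonlinear Schr\"odinger equation on an arbitrary flat torus, both with a Fourier multiplier and with a fixed multiplicative potential of any size and no external parameters.
\end{abstract}

\section{Introduction}

This paper concerns the existence and linear stability of quasi-periodic solutions of
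\begin{equation}\label{nls}
\ii u_t-\Delta u+V(x)u+f(x,|u|^2)u=0,\qquad x\in\T_\Gamma=\R^d/\Gamma .
\end{equation}
Here $d\ge1$, $\Gamma$ is any lattice, $V$ and $f$ are real analytic, and $f(x,|u|^2)=a(x)|u|^2+O(|u|^4)$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta+V$ and $\phi_j$ real orthonormal eigenfunctions. Choose a set $S$ of $b$ indices and put $\omega^0=(\lambda_j)_{j\in S}$, $\Omega=(\lambda_j)_{j\notin S}$, $\la k\ra=1+|k|$. We use two hypotheses.
\begin{itemize}
\item[(M)] There are $\gamma,\tau>0$ such that $|\omega^0\cdot k+\Omega\cdot l|\ge\gamma\la k\ra^{-\tau}$ whenever $k\in\Z^b$, $l$ has \emph{non-negative} integer entries, $|l|\le2$ and $(k,l)\neq0$.
\item[(T)] The matrix $\cB_{ij}=(2-\delta_{ij})\int a\,\phi_i^2\phi_j^2$, $i,j\in S$, is invertible.
\end{itemize}
If $a\not\equiv0$, then for every $\Gamma$ and $S$ they hold for a dense set of potentials. Proposition~\ref{generic} gives a stronger statement.

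\begin{Theorem}\label{T1}
Assume {\rm (M)} and {\rm (T)}. For every $m$ and all small $\delta>0$ there is a compact set $\cC_\delta\subset[\delta,2\delta]^b$, of relative measure at least $1-\delta^m$, such that for $\eta\in\cC_\delta$ equation \eqref{nls} has an analytic quasi-periodic solution
\[
u(t,x)=\sum_{j\in S}\sqrt{\eta_j}\,e^{\ii\omega_jt}\phi_j(x)+O(\delta^{5/6})
\]
with Diophantine frequency $\omega$. The corresponding torus is reducible and linearly stable in Sobolev and analytic norms, in the sense of Definition~\ref{red}.
\end{Theorem}

We also treat the usual model with external parameters. Fix distinct points $n^{(1)}=0,n^{(2)},\dots,n^{(b)}$ of the dual lattice. Let $\mathbb M_\xi$ multiply $e^{\ii n^{(j)}\cdot x}$ by $\xi_j$ and annihilate the other exponentials.

\begin{Theorem}\label{T2}
For every lattice $\Gamma$ there are compact sets $\cC_\delta\subset[0,1]^b$, whose measure tends to $1$ as $\delta\to0$, such that for $\xi\in\cC_\delta$ the equation
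\[
\ii u_t-\Delta u+\mathbb M_\xi u+f(x,|u|^2)u=0,\qquad x\in\T_\Gamma,
\]
has an analytic quasi-periodic solution of size $\sqrt\delta$ with $b$ frequencies, lying on a reducible and linearly stable torus.
\end{Theorem}

Both results follow from the abstract Theorem~\ref{KAM}.

Let us recall what was known for $d\ge2$. Bourgain \cite{B98,B05} constructed quasi-periodic solutions on the square torus by a multiscale analysis. Berti and Bolle \cite{BB13} treated the forced NLS with a multiplicative potential, and in \cite{BB20} the autonomous wave equation. Berti and Maspero \cite{BM} treated forced equations on arbitrary flat tori. See also Wang \cite{W}, and You and Yuan \cite{YY} for Gevrey solutions. These works give no information on linear stability.

Reducible tori were obtained by Eliasson and Kuksin \cite{EK} for convolution potentials on the square torus, through the T\"oplitz--Lipschitz property. Procesi and Xu \cite{PX} introduced quasi-T\"oplitz functions and proved Theorem~\ref{T2} for the square torus and $f$ independent of $x$. Their method was extended to the completely resonant equation in \cite{PP}. In these papers a T\"oplitz structure reduces the conditions
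\begin{equation}\label{second}
|\omega\cdot k+\Omega_n-\Omega_{n'}|\ge\gamma\la k\ra^{-\tau}
\end{equation}
to finitely many for each $k$. This uses that the numbers $|n|^2$ are integers and that the potential is diagonal or small. On an irrational torus the differences $|n|^2-|n'|^2$ are dense in $\R$, even for a suitable fixed $n-n'$, and \eqref{second} fails for every $\omega$. In finite dimension He, Shi, Shi and Yuan \cite{HSSY}, building on \cite{B97}, proved linear stability without \eqref{second}. They keep an angle dependent Hermitian term in the normal form and use the conservation of the $\ell^2$ norm.

Theorem~\ref{KAM} shows that the quasi-T\"oplitz hypothesis can be deleted from the abstract theorem of \cite{PX}, and that conservation of momentum can be weakened to off-diagonal decay (Remark~\ref{compare}). To our knowledge, Theorems~\ref{T1} and~\ref{T2} give the first reducible, linearly stable KAM tori for the NLS in dimension $d\geq2$ with a general large multiplicative potential, or on a general flat torus.

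There are two limitations. First, our reducing transformation is bounded and has analytic columns, but unlike those of \cite{EK,PX} it need not be continuous in the angles in operator norm. Proposition~\ref{sharp} shows that this cannot be avoided. Second, (M) is a Diophantine condition. It excludes resonant potentials such as $V=0$, and we do not prove Theorem~\ref{T1} for an open set of potentials.

\subsection{Outline of the strategy}

As in \cite{HSSY}, our normal forms are $\omega\cdot I+\la\cA(\theta)z,\bar z\ra$ with $\cA(\theta)$ Hermitian. The homological equations then involve the Floquet operator $\cH=\ii\omega\cdot\partial_\theta+\cA(\theta)$. The main step is Proposition~\ref{green}. It says that for every Diophantine $\omega$, at every energy, the Green function $G$ of a box has the same exponential decay as the matrix of $\cH$, with a prefactor at most $\exp(C\log^q(2+\|G\|))$. No parameters are excluded to obtain this.

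The induction on scales, the counting of resonant sites and the reduction to those sites follow \cite{B05,BB13}. The gain from a strictly concave weight is also used in \cite{YY}. The known separation lemmas bound the length of a chain of resonant sites all of whose steps are short. As pointed out in \cite{W,YY}, this does not appear to give exponential decay, since clusters are larger than the gaps between them. The new ingredient is Lemma~\ref{sparse}, which bounds chains whose steps are short only \emph{on average}. Its proof uses a variant of the cuts of \cite{PX}.

Once the tori are constructed we remove a null set of parameters, so that a box centered at $0$ and a distant box are never resonant at the same energy. By the two-box argument of localization theory \cite{vDK}, $\cH$ has pure point spectrum. Its eigenfunctions are the columns of the reducing transformation.

\section{Notations and definitions}

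\subsection{Function spaces and norms}

Let $\cL\subset\R^d$ be the dual lattice of $\Gamma$, and $Z\subset\cL$ an infinite set of \emph{normal sites}. Fix $p_0,\rho\ge0$, put $\varpi_n=\la n\ra^{p_0}e^{\rho|n|}$, and let $\ell$ be the space of sequences with $\|z\|=\sum_{n\in Z}\varpi_n|z_n|<\infty$. We write $\zeta=(z,\bar z)\in\ell\times\ell$ and, for $0<r,s\le1$,
\[
\cD(r,s)=\{(\theta,I,\zeta):\ |\mathrm{Im}\,\theta|<s,\ |I|<r^2,\ \|\zeta\|<r\},
\]
where $\theta$ ranges over the complexification of $\T^b=\R^b/2\pi\Z^b$. Hamiltonians are holomorphic, real on the real subspace, and taken modulo constants. Hamilton's equations are $\dot\theta=H_I$, $\dot I=-H_\theta$, $\dot z=\ii H_{\bar z}$. We denote by $\ad_FG=\{G,F\}$ the derivative of $G$ along the flow of $F$.

Off-diagonal decay is encoded as analyticity with respect to translations. For $y\in\R^d$ let $F^y$ be obtained from $F$ by the substitution $z_n\to e^{\ii n\cdot y}z_n$, $\bar z_n\to e^{-\ii n\cdot y}\bar z_n$. We require that the vector field of $F^y$ extend holomorphically to $|\mathrm{Im}\,y|<s$, and set
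\[
[F]_{r,s}=\sup_{|\mathrm{Im}\,y|<s}\ \sup_{\cD(r,s)}\big(|\partial_IF^y|+r^{-2}|\partial_\theta F^y|+r^{-1}\|\partial_\zeta F^y\|\big).
\]
If $F$ depends on a parameter $\xi$ in a compact set, $\|F\|_{r,s}$ is the supremum of $[F]_{r,s}$ plus the Lipschitz constant of $F$ in this norm. We give $I$ degree $2$ and $\zeta$ degree $1$.

\begin{Lemma}\label{cauchy}
{\rm(i)} If $r/2\le r'<r$, $s'<s$ and $\sigma=\min(s-s',1-r'/r)$, then
\[
\|\ad_F^jG\|_{r',s'}\le j!\,(C\sigma^{-1}\|F\|_{r,s})^j\|G\|_{r,s}.
\]
{\rm(ii)} Let $R$ be the part of $P$ of degree at most $2$. Then $\|R\|_{r',s}\le C\|P\|_{r,s}$ for all $r'\ge r$, and the same holds for the parts of $R$ of given degrees in $I,z,\bar z$. For $t\le1/2$,
\[
\|P-R\|_{tr,s}\le Ct\|P\|_{r,s},\qquad\|P\|_{tr,s}\le t^{-2}\|P\|_{r,s}.
\]
\end{Lemma}

\begin{proof}
Since $\{G,F\}^y=\{G^y,F^y\}$, the variable $y$ is a passive parameter. Item (i) is Cauchy's estimate for the commutator of vector fields, applied $j$ times with loss $\sigma/j$. For (ii), each homogeneous part is an average over rotations of $I,z,\bar z$, and the norm of the part of degree $j$ is proportional to $r^{j-2}$.
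\end{proof}

\subsection{Matrices}

A \emph{site} is a point $x=(k,n)\in\Z^b\times\cL$, and $|x|=|k|+|n|$. For a matrix $M$ indexed by sites and a pseudometric $\psi$, let $|M|_\psi$ be the supremum of the row sums and column sums of $|M(x,x')|e^{\psi(x,x')}$. This norm is submultiplicative and dominates the $\ell^2$ operator norm $\|M\|$. We shall use weights
\begin{equation}\label{w}
w(x,x')=\varrho(x,x')+|x-x'|^{1/2},\qquad\varrho\ \text{a pseudometric}.
\end{equation}
If a chain from $x$ to $x'$ has steps of lengths $t_1,\dots,t_h$, and $t_{i_*}$ is the largest, then $(\sum t_i)^{1/2}\le t_{i_*}^{1/2}+\frac12\sum_{i\ne i_*}t_i^{1/2}$. Hence
\begin{equation}\label{concave}
\sum_{i=1}^hw(x_{i-1},x_i)\ge w(x,x')+\frac12\sum_{i\ne i_*}t_i^{1/2}.
\end{equation}

Functions of $\theta$ are expanded in the basis $e^{-\ii k\cdot\theta}$. A matrix function $W(\theta)$ on $Z$, Hermitian for real $\theta$, is identified with the Hermitian matrix $\widehat W_{nn'}(k-k')$ on $\Z^b\times Z$. Put $h_W=\la Wz,\bar z\ra=\sum W_{nn'}\bar z_nz_{n'}$. Its norm does not depend on $r$. For $j=1,2$ define on $\Z^b\times Z^j$
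\[
\varrho_s(x,x')=s|k-k'|+\sum_{i\le j}\big(s|n_i-n_i'|+|\log(\varpi_{n_i}/\varpi_{n_i'})|\big),
\]
and let $|\cdot|_s$ be the norm with weight \eqref{w} and $\varrho=\varrho_s$. Both $W$ and its transpose occur in the vector field of $h_W$. Analyticity in $(\theta,y)$ therefore gives $|W(x,x')|\le C[h_W]_se^{-\varrho_s(x,x')}$. Summing over sites,
\begin{equation}\label{conv}
|W|_{s-\sigma}\le e^{C/\sigma}[h_W]_s,\qquad[h_W]_s+[\partial_\theta h_W]_s\le C|W|_s .
\end{equation}

Let now $F$ be independent of $I,z$ and homogeneous of degree $j\le2$ in $\bar z$, with symmetric coefficients $F(x)$, $x\in\Z^b\times Z^j$. For $j=0,1,2$ respectively, put
\[
\varphi_s(x)=s|k|,\qquad s|k|+s|n|+\log\varpi_n,\qquad s|k|+s|n_1+n_2|+|\log(\varpi_{n_1}/\varpi_{n_2})|.
\]
Then $|\varphi_s(x)-\varphi_s(x')|\le\varrho_s(x,x')$ and, in the same way,
\begin{equation}\label{coef}
C^{-1}\sigma^C[F]_{r,s-\sigma}\le r^{j-2}\sup_x|F(x)|e^{\varphi_s(x)}\le C[F]_{r,s}.
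\end{equation}
These estimates are linear, so they apply to Lipschitz constants as well.

\subsection{Reducibility}

Let $h^{p,\beta}$ be the $\ell^2$ space with weight $\la n\ra^pe^{\beta|n|}$. Suppose that near an invariant torus the Hamiltonian has the form
\begin{equation}\label{nf}
\omega\cdot I+\la\cA(\theta)z,\bar z\ra+O(|I|^2+|I|\|\zeta\|+\|\zeta\|^3).
\end{equation}
The linearized flow preserves $I$, and on $I=0$ its normal part is $\dot z=\ii\cA(\theta+\omega t)z$.

\begin{Definition}\label{red}
The torus is \emph{reducible and linearly stable} if there are a countable set $\A$, points $n_\alpha\in Z$, real numbers $\mu_\alpha=|n_\alpha|^2+O(1)$, unitary maps $U(\theta):\ell^2(\A)\to\ell^2(Z)$ with analytic columns, and $\beta_0>0$, with the following properties.
\begin{itemize}
\item[(a)] The substitution $z=U(\theta+\omega t)v$ turns the normal equation into $\dot v_\alpha=\ii\mu_\alpha v_\alpha$.
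\item[(b)] For $p\in\R$ and $|\beta|\le\beta_0$, $U(\theta)$ and its inverse are uniformly bounded in $h^{p,\beta}$, the index $\alpha$ being weighted like $n_\alpha$. Moreover $U$ is a $C^\infty$ function of $\theta$ with values in the operators $h^{p,\beta}\to h^{p',\beta}$, for every $p'<p$.
\end{itemize}
In particular $\|z(t)\|_{h^{p,\beta}}\le C\|z(0)\|_{h^{p,\beta}}$ for all $t\in\R$.
\end{Definition}

\section{Sparse sets}

Fix $\omega\in\R^b$ with $|\omega|\le C_0$, and set
\[
D(x)=\omega\cdot k+|n|^2,\qquad b_1=3b+d+1,\qquad q_0=6(d^2+b_1+2),\qquad q=q_0^{\,d+2}.
\]
In this section $B$ is a real number, large in terms of $\cL,b,C_0$.

\begin{Definition}
A set $Y$ of sites is \emph{$B$-sparse} if any distinct points $x_0,\dots,x_h\in Y$ satisfy
\[
\sum_{i=1}^h|x_i-x_{i-1}|^{1/2}\ge Bh-B^q .
\]
\end{Definition}

\subsection{Cuts}

For $n\in\cL$ and $R\ge1$ let $M_n(R)$ be the span of the vectors $v\in\cL$ with $|v|\le R$ and $|n\cdot v|\le R$. The volume spanned by independent lattice vectors is bounded below. By Cramer's rule,
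\begin{equation}\label{cramer}
|n\cdot v|\le CR^d|v|\qquad\text{for all }v\in M_n(R).
\end{equation}
Put $R_i=B^{q_0^{i+1}}$ for $0\le i\le d+1$. The $d+2$ spaces $M_n(R_i)$ increase with $i$, so $M_n(R_i)=M_n(R_{i+1})$ for some $i\le d$. We call the first such $i$ the \emph{cut} of $n$.

\begin{Lemma}\label{sparse}
Let $E\in\R$ and suppose that:
\begin{itemize}
\item[\rm(i)] each $x\in Y$ is within distance $B^2$ of a site $x^*=(k^*,n^*)$ with $|D(x^*)-E|\le B$;
\item[\rm(ii)] for each $n$, every subset of $\{k:(k,n)\in Y\}$ of diameter at most $B^q$ has at most $B^{b_1}$ elements.
\end{itemize}
Then $Y$ is $B$-sparse.
\end{Lemma}

\begin{proof}
Give $x\in Y$ the cut of $n^*$. Suppose $x,\tilde x\in Y$ both have cut $i$ and $|x-\tilde x|\le R_{i+1}^{1/3}$. Put $v=\tilde n^*-n^*$. By (i), both $|v|$ and $\big||\tilde n^*|^2-|n^*|^2\big|$ are at most $CR_{i+1}^{1/3}$. Hence $|n^*\cdot v|$ and $|\tilde n^*\cdot v|$ are at most $R_{i+1}$. By the definition of the cut, $v\in M_{n^*}(R_i)\cap M_{\tilde n^*}(R_i)$, and \eqref{cramer} gives
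\[
|v|^2=\tilde n^*\cdot v-n^*\cdot v\le CR_i^d|v|.
\]
So $|n-\tilde n|\le CR_i^d$. By (ii), the number of points with cut $i$ within distance $R_{i+1}^{1/3}$ of $x$ is at most an integer $m_i\le CR_i^{d^2}B^{b_1}$. The choice of $q_0$ ensures $R_{i+1}^{1/6}\ge(d+1)Bm_i$.

Now take distinct $x_0,\dots,x_h\in Y$. Some cut $i$ occurs $h_i\ge h/(d+1)$ times. Among any $m_i+1$ consecutive occurrences, one is farther than $R_{i+1}^{1/3}$ from the first. Since the square root is subadditive, that portion of the chain contributes at least $R_{i+1}^{1/6}$ to the sum. There are at least $h_i/m_i-1$ such portions with no step in common. The sum is therefore at least $Bh-R_{i+1}^{1/6}\ge Bh-B^q$.
\end{proof}

\subsection{Inversion on a sparse set}

From now on $w$ is any weight \eqref{w}. The constants do not depend on $\varrho$.

\begin{Lemma}\label{wiener}
Let $X$ be a matrix on a $B$-sparse set $Y$. If $|X|_w\le e^{B/8}$ and $\|X^{-1}\|\le e^{B/8}$, then $|X^{-1}|_w\le e^{3B^q}$.
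\end{Lemma}

\begin{proof}
For $x,x'\in Y$ let $\psi(x,x')$ be the infimum of $\sum(w(x_{i-1},x_i)-B/2)_+$ over chains in $Y$ from $x$ to $x'$. This is a pseudometric, and it suffices to use chains of distinct points. Removing the longest step splits such a chain into two, so sparseness gives $\sum_{i\ne i_*}t_i^{1/2}\ge B(h-1)-2B^q$. By \eqref{concave},
\begin{equation}\label{psi}
\psi\ge w-B^q-B/2 .
\end{equation}

Call \emph{clusters} the classes of points of $Y$ connected by steps with $w\le B/2$. A chain of distinct points with such steps has $Bh/2\ge Bh-B^q$. So clusters have diameter at most $B^{q+1}$, and at most $B^C$ elements. Within a cluster $\psi=0$, and between different clusters $\psi\le w-B/2$.

Write $X=X_0+X_1$, where $X_0$ is the block diagonal part with respect to the clusters. Then $|X_1|_\psi\le e^{-3B/8}$. Hence $\|X_0^{-1}\|\le2e^{B/8}$ and, in view of the size of the blocks, $|X_0^{-1}|_\psi\le e^{B/4}$. The Neumann series gives $|X^{-1}|_\psi\le2e^{B/4}$, and we conclude by \eqref{psi}.
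\end{proof}

\section{Green functions}

Consider on $\ell^2(\Z^b\times Z)$ the self-adjoint operator $\cH=D+T$, $T=V+W$. Here $V$ and $W$ are Hermitian and commute with translations in $k$, and $V$ is diagonal in $k$. A \emph{box} is the intersection of $\Z^b\times Z$ with a product of $b+d$ intervals, possibly unbounded. We write $\cH_\Lambda$ for the restriction to $\Lambda$, and $G_\Lambda(E)=(\cH_\Lambda-E)^{-1}$.

\begin{Proposition}\label{green}
Given $\cL,b,C_0\ge1,\gamma,\tau$ there are $\eps_*\in(0,1)$ and $C$ with the following property. Suppose that $|\omega|\le C_0$, $|V|_w\le C_0$, $|W|_w\le\eps_*$, and $|\omega\cdot k|\ge\gamma\la k\ra^{-\tau}$ for $k\ne0$. Then for every box $\Lambda$ and every real $E\notin\spec\cH_\Lambda$,
\[
|G_\Lambda(E)|_w\le\exp\big(C\log^q(2+\|G_\Lambda(E)\|)\big).
\]
\end{Proposition}

We first isolate the step of the induction.

\begin{Lemma}\label{glue}
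Let $B\ge B_0(\cL,b,C_0)$ and $\|G_\Lambda(E)\|\le e^{B/100}$. Let $Y\subset\Lambda$ be $B$-sparse. Suppose there are matrices $Q,J$ on $\Lambda$, whose rows indexed by $Y$ vanish, such that
\[
Q(\cH_\Lambda-E)=\one_{\Lambda\setminus Y}+J,\qquad|Q|_w\le e^{B/100},\qquad\sum_{h\ge0}|J^h|_w\le e^{B/100}.
\]
Then $|G_\Lambda(E)|_w\le e^{4B^q}$.
\end{Lemma}

\begin{proof}
Write $G=G_\Lambda(E)$ and $\cE=(1+J)^{-1}$. Multiplying the identity by $G$ we get
\begin{equation}\label{G1}
G=\cE Q+\cE\one_YG .
\end{equation}
The matrix $M=(D-E+\ii)^{-1}(\cH_\Lambda-E)$ satisfies $|M|_w\le C$. Its inverse $1+G(\ii-T)$ has operator norm at most $Ce^{B/100}$. Put $M_Y=M\cE\one_Y:\ell^2(Y)\to\ell^2(\Lambda)$. Since $\one_Y\cE=\one_Y$, we have $\|M_Yu\|\ge\|u\|/\|M^{-1}\|$. Thus $X=M_Y^*M_Y$ satisfies the hypotheses of Lemma~\ref{wiener}. Applying $M$ to \eqref{G1} gives
\[
\one_YG=X^{-1}M_Y^*\big((D-E+\ii)^{-1}-M\cE Q\big).
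\]
We insert this in \eqref{G1} and multiply the bounds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{green}]
It suffices to show that for all $B\ge B_0$, all boxes and all $E$,
\begin{equation}\label{PB}
\|G_\Lambda(E)\|\le e^{B/200}\quad\Longrightarrow\quad|G_\Lambda(E)|_w\le e^{5B^q}.
\end{equation}
Let $B_1$ be a large constant, independent of $\eps_*$.

\emph{The case $B\le B_1$.} Let $G^0$ be the Green function for $W=0$. If $\eps_*$ is small in terms of $B_1$, then $\|G^0\|\le e^{B/100}$. As $G^0$ is diagonal in $k$, we may work with a single $k$. Take
\[
Y=\{|D-E|\le2C_0\},\qquad Q=\one_{\Lambda\setminus Y}(D-E)^{-1},\qquad J=QV.
\]
The set $Y$ is $B$-sparse by Lemma~\ref{sparse}, and $|J|_w\le1/2$. Lemma~\ref{glue} gives $|G^0|_w\le e^{4B^q}$. A Neumann series in $W$ yields \eqref{PB}, provided $2\eps_*\le e^{-4B_1^q}$.

\emph{The case $B>B_1$.} Put $B'=\log^2B\in[B_0,B-1]$. By induction we may assume \eqref{PB} for $B'$. For $x\in\Lambda$ let $\Lambda(x)=\Lambda\cap(x+[-B,B]^{b+d})$, and set
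\[
Y=\{x\in\Lambda:\ \dist(E,\spec\cH_{\Lambda(x)})<e^{-B'/200}\}.
\]
We check that $Y$ is $B$-sparse. If $x\in Y$, some site of $\Lambda(x)$ has $|D-E|\le\|T\|+1$. This is condition (i) of Lemma~\ref{sparse}. For (ii), fix $n$. As $k$ varies, the box $\Lambda(k,n)-(k,0)$ takes at most $(B+1)^{2b}$ values, each with at most $CB^{b+d}$ sites. Translation by $k$ adds $\omega\cdot k$ to the spectrum. So there is a set of at most $B^{b_1}$ real numbers such that, whenever $(k,n)\in Y$, the number $E-\omega\cdot k$ is within $e^{-B'/200}$ of one of them. Distinct $k,k'$ with $|k-k'|\le B^q$ cannot use the same number, because
\[
|\omega\cdot(k-k')|\ge\gamma(1+B^q)^{-\tau}>2e^{-B'/200}.
\]
This proves (ii).

For $x\notin Y$ define the rows
\[
Q(x,\cdot)=G_{\Lambda(x)}(E)(x,\cdot),\qquad J(x,\cdot)=Q(x,\cdot)\,T\,\one_{\Lambda\setminus\Lambda(x)}.
\]
They satisfy the identity in Lemma~\ref{glue}. By the inductive hypothesis, $|Q|_w$ and $|J|_w$ are at most $CB^{b+d}e^{5B'^q}\le e^{B^{1/4}}$. Moreover $J(x,x')=0$ unless $|x-x'|>B$. By \eqref{concave},
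\[
|J^h|_w\le|J|_w^h\,e^{-(h-1)B^{1/2}/2}.
\]
Hence $\sum_h|J^h|_w\le1+2e^{B^{1/4}}$, and Lemma~\ref{glue} gives \eqref{PB}.
\end{proof}

\section{An abstract KAM theorem}

We consider on $\cD(r,s)$ the family of Hamiltonians
\begin{equation}\label{H}
H=\xi\cdot I+\la(A(\xi)+W(\theta,\xi))z,\bar z\ra+P(\theta,I,\zeta,\xi),
\end{equation}
under the following hypotheses, in which $L$ is an arbitrary constant.

\medskip\noindent(A1) \emph{Parameters.} The frequency $\xi$ ranges over a compact set $\cO\subset\{|\xi|\le L\}$.

\smallskip\noindent(A2) \emph{Normal operator.} $A=\diag(|n|^2)+V(\xi)$, with $V$ Hermitian, independent of $\theta$, and $\|h_V\|_s\le L$.

\smallskip\noindent(A3) \emph{Hermitian term.} $W$ is Hermitian, $\|h_W\|_s\le L$, and $[h_W]_s\le\eps$ for every $\xi$.

\smallskip\noindent(A4) \emph{Perturbation.} $\|P\|_{r,s}\le\eps$.

\medskip
Let $\Omega(\xi)$ be the sequence of eigenvalues of $A(\xi)$. Given $\gamma>0$ and $\tau\ge1$, put $K=\eps^{-1/(\tau+2)}$. Let $\cO_\gamma$ be the set of $\xi\in\cO$ such that
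\[
|\xi\cdot k+\Omega(\xi)\cdot l|\ge\gamma\la k\ra^{-\tau}\qquad\text{for }|k|\le K,\ l\ge0,\ |l|\le2,\ (k,l)\ne0 .
\]

\begin{Theorem}\label{KAM}
For every $m\geq1$ there is $\eps_0=\eps_0(\cL,b,p_0,\rho,s,L,\gamma,\tau,m)>0$, independent of $r$ and $\cO$, such that the following holds. Assume {\rm(A1)--(A4)} with $\eps\le\eps_0$. Then there is a compact set $\cC\subset\cO_\gamma$ with $\meas(\cO_\gamma\setminus\cC)\le\eps^m$ such that, for $\xi\in\cC$:
\begin{itemize}
\item[\rm(i)] there is an analytic symplectic map $\Phi:\cD(r/2,s/4)\to\cD(r,s)$ such that $H\circ\Phi$ has the form \eqref{nf}, with $\omega$ Diophantine and $\cA(\theta)$ Hermitian. The differences $\Phi-\mathrm{id}$, $\omega-\xi$ and $\cA-A-W$ are $O(\eps)$, together with their Lipschitz constants in $\xi$;
\item[\rm(ii)] the invariant torus $\Phi(\T^b\times\{0\})$ is reducible and linearly stable.
\end{itemize}
\end{Theorem}

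The components of $\Phi-\mathrm{id}$ are measured with the weights $1,r^{-2},r^{-1}$.

\begin{Remark}\label{compare}
Suppose $A\ge c>0$, and the Lipschitz constant of $V$ as an operator on $\ell^2$ is less than $1/2$. For $k\neq0$ the function $\xi\cdot k+\Omega\cdot l$ then increases at a rate proportional to $|k|$ in the direction of $k$. It can be small for at most $C\la k\ra^d$ values of $l$. Hence $\meas(\cO\setminus\cO_\gamma)=O(\gamma)$ if $\tau>b+d$.

This is the case in the abstract theorem of \cite{PX}, once the frequency is taken as parameter, and with Lipschitz dependence in place of Whitney $C^1$ dependence. There $V$ is diagonal, $W=0$, $p_0=d+1$, and $P$ conserves momentum. Conservation of momentum means $P^y(\theta,I,\zeta)=P((\theta_j-n^{(j)}\cdot y)_j,I,\zeta)$. So, after $s$ is reduced by a constant factor, our norm of $P$ is bounded by the ordinary norm of its vector field. No quasi-T\"oplitz hypothesis is needed.
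\end{Remark}

\subsection{Application to the NLS}

Take $p_0=0$, and $\rho,s>0$ small. The weight $e^{\rho|n|}$ defines an algebra of analytic functions on $\T_\Gamma$. Let $g(x,\cdot)$ be the primitive of $f(x,\cdot)$ vanishing at $0$. The nonlinear part of the Hamiltonian is $\int g(x,|u|^2)\,dx$, for the normalized measure.

In both applications $u=\sum_jv_j\phi_j+\cU z$, where the $\phi_j$ are analytic and $\cU-1$ has matrix elements $O(e^{-c(|n|+|n'|)})$. Translating $z$ by $y$ is equivalent to translating $g$, $\phi_j$ and the kernel of $\cU$ by $-y$. So the vector field of the nonlinear part extends to $|\mathrm{Im}\,y|<s$, and is $O(\|(v,\zeta)\|^3)$ there.

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\phi_j=e^{\ii n^{(j)}\cdot x}$, $Z=\cL\setminus\{n^{(j)}\}$, $\cU=1$, $v_j=\sqrt{\delta+I_j}\,e^{\ii\theta_j}$ and $r=\sqrt\delta/2$. After a translation of the parameters we obtain \eqref{H} with $V=W=0$ and $\|P\|_{r,s}\le C\delta$. We apply Theorem~\ref{KAM} and Remark~\ref{compare}, letting $\gamma\to0$ slowly as $\delta\to0$.
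\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose any $b$ points of $\cL$, and let $Z$ be their complement. Let $\cU$ be a unitary operator that maps the corresponding exponentials to the $\phi_j$, $j\in S$, and is the identity on the orthogonal complement of these $2b$ functions. Then $\cU^*(-\Delta+V)\cU$ differs from $-\Delta+V$ by a finite rank operator with analytic kernel. Its restriction $A$ to $Z$ satisfies (A2) and has spectrum $\Omega$. The quadratic part of the Hamiltonian is $\sum\lambda_j|v_j|^2+\la Az,\bar z\ra$.

We perform one step of Birkhoff normal form, as in \cite{KP}. The quartic terms of degree at most two in $\zeta$ are of the types
\[
v^2\bar v^2,\qquad v^2\bar v\bar z,\qquad v^2\bar z^2,\qquad v\bar vz\bar z,
\]
and their conjugates. We keep the last type and the terms $|v_i|^2|v_j|^2$. To remove the others we must invert, for finitely many $k$, the number $\omega^0\cdot k$ and the operators $\omega^0\cdot k+A$ and $\omega^0\cdot k+A\otimes1+1\otimes A$. By (M) the inverses exist. By Proposition~\ref{green} with $W=0$, on the lattices $\cL$ and $\cL\times\cL$, they have finite norm $|\cdot|_s$. By \eqref{coef}, after reducing $s$, the generating function has a bounded cubic vector field for $|\mathrm{Im}\,y|<s$. Its time one map transforms the Hamiltonian into
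\[
\sum\lambda_j|v_j|^2+\la Az,\bar z\ra+\frac12\sum\cB_{ij}|v_i|^2|v_j|^2+2\int a\,\Big|\sum v_j\phi_j\Big|^2|\cU z|^2+H_4+H_6 .
\]
Here $H_4$ is quartic and at least cubic in $\zeta$, and the vector field of $H_6$ is $O(\|(v,\zeta)\|^5)$.

Set $v_j=\sqrt{\eta_j+I_j}\,e^{\ii\theta_j}$ with $\eta\in[\delta,2\delta]^b$, and $r=\delta^{5/6}$. By (T) we may use $\xi=\omega^0+\cB\eta$ as parameter. Let $h_W$ be the integral term evaluated at $I=0$, and let $P$ collect the terms not in $\xi\cdot I+\la(A+W)z,\bar z\ra$. Then
\[
[h_W]_s\le C\delta,\qquad[P]_{r,s}\le C(r^2+\delta^{1/2}r+\delta^3r^{-2})\le C\delta^{4/3}.
\]
These bounds hold for complex $\eta$ within $\delta/2$ of $[\delta,2\delta]^b$. By Cauchy's estimate, (A1)--(A4) hold with $\eps=C\delta^{1/3}$.

For $|k|\le K$ we have $|(\xi-\omega^0)\cdot k|\le C\eps^3K\ll K^{-\tau}$. So (M) implies $\cO_{\gamma/2}=\cO$. Theorem~\ref{KAM}, with exponent $3(m+b+1)$ in place of $m$, gives the tori and the measure estimate. The largest correction to $u$ comes from the change of angle, and is $O(\eps\sqrt\delta)=O(\delta^{5/6})$.
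\end{proof}

The next two propositions are proved in the Appendix. Let $\cV$ be the Banach space of real potentials with $\sum|\widehat V_n|e^{s|n|}<\infty$, for a fixed $s>0$.

\begin{Proposition}\label{generic}
Fix $\Gamma$, $S$ and $a\not\equiv0$. There is an open dense set of potentials $V\in\cV$ with the following property. Condition {\rm(T)} holds, and there are trigonometric polynomials $V_1,\dots,V_b$ such that $V+\sum t_jV_j$ satisfies {\rm(M)} for almost every small $t\in\R^b$.
\end{Proposition}

\begin{Proposition}\label{sharp}
Let $e\in\cL$ be such that $\{n\cdot e:n\in\cL\}$ is dense in $\R$. Let $\eps\ne0$ and $\omega\in\R$, and let $\mathcal S(t,\theta)$ be the propagator on $L^2(\T_\Gamma)$ of
\[
u_t=\ii\big(-\Delta+2\eps\cos(\theta+\omega t+e\cdot x)\big)u .
\]
There is no norm continuous family $U(\theta)$ of invertible operators such that $U(\theta+\omega t)^{-1}\mathcal S(t,\theta)U(\theta)$ is independent of $\theta$.
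\end{Proposition}

Up to a constant shift of the spectrum, this is the normal equation of a Hamiltonian \eqref{H} with $b=1$ and $P=0$. So one cannot take $p'=p$ in Definition~\ref{red}(b).

\section{KAM step}

At each step the Hamiltonian is $\cN+P$, where
\[
\cN=\omega(\xi)\cdot I+\la\cA z,\bar z\ra,\qquad\cA=\diag(|n|^2)+V(\xi)+W(\theta,\xi).
\]
In this section $r,s,\eps,W$ denote the current values. Let $\cH^{(1)}=\ii\omega\cdot\partial_\theta+\cA$ act on $\Z^b\times Z$, and let $\cH^{(2)}=\ii\omega\cdot\partial_\theta+\cA\otimes1+1\otimes\cA$ act on $\Z^b\times Z^2$. They are operators of the type considered in Section~4, for the lattices $\cL$ and $\cL\times\cL$. Put
\[
\tau_1=2b+d+1+2\tau+2(\tau+2)(m+1).
\]
We make the standing assumption
\begin{equation}\label{S}
|\omega|\le C_0,\quad\mathrm{Lip}(\omega-\xi)\le\tfrac14,\quad|V|_s\le C_0,\quad|W|_s\le\eps_*/2,\quad\mathrm{Lip}_{|\cdot|_s}(V+W)\le C_0 .
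\end{equation}
Here $C_0$ depends on the data of Theorem~\ref{KAM}. The constants $\eps_*$ and $q$ are those of Proposition~\ref{green} for $2C_0,\gamma/4,\tau_1$, chosen to serve for both lattices.

\subsection{The non-resonant set}

Let $K_0$ be a large integer, fixed in Lemma~\ref{hom}. For $j=1,2$ set
\[
N_k=K_0+\Big\lfloor\frac{|k|}{20b}\Big\rfloor,\qquad\Lambda_k=(k+[-N_k,N_k]^b)\times Z^j .
\]
We say that $\xi$ is \emph{$\gamma'$-non-resonant at $k$} if
\begin{equation}\label{NR}
|\omega\cdot k|\ge\gamma'\la k\ra^{-\tau_1}\ \ (\text{if }k\ne0),\qquad\dist(0,\spec\cH^{(j)}_{\Lambda_k})\ge\gamma'N_k^{-\tau_1}\ \ (j=1,2).
\end{equation}
The eigenvalues of $\cH^{(j)}_{\Lambda_k}$ are $\omega\cdot k+E_i$, where $E_1\le E_2\le\cdots$ are the eigenvalues on the centered box $\Lambda_k-k$.

\begin{Lemma}\label{meas}
Assume \eqref{S}, and let $|k|$ be larger than a constant. For all $i,i'$ and $t>0$, each of the inequalities
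\[
|\omega\cdot k|<t,\qquad|\omega\cdot k+E_i|<t,\qquad|\omega\cdot k+E_i-E_{i'}|<t
\]
defines a set of parameters of measure at most $Ct$. Moreover $E_i\le t$ implies $i\le C|k|^b(t+|k|)^d$.
\end{Lemma}

\begin{proof}
By the min-max principle, $E_i$ has Lipschitz constant at most $\frac54\sqrt b\,N_k+2C_0\le|k|/8$. On lines parallel to $k$, the difference quotients of $\omega\cdot k$ are at least $3|k|/4$. So those of all three functions are at least $|k|/2$, and Fubini's theorem gives the first claim. The second follows from min-max, by comparison with $D$.
\end{proof}

\subsection{The homological equation}

\begin{Lemma}\label{hom}
Assume \eqref{S}, and let $\xi$ be $\gamma/4$-non-resonant at every $k$. Let $0<s'\le s$ and $|g(x)|\le e^{-\varphi_{s'}(x)}$. Then $\cH^{(j)}u=g$ has a unique bounded solution, and
\[
|u(x)|\le Ce^{|k|^{1/2}}e^{-\varphi_{s'}(x)}.
\]
\end{Lemma}

\begin{proof}
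Let $w$ be the weight \eqref{w} with $\varrho=\varrho_{s'}$. By Proposition~\ref{green} and \eqref{NR}, $|G_{\Lambda_k}(0)|_w\le\exp(C\log^qN_k)$, with $C$ independent of $K_0\ge2$. For $x'=(k',n')$ define the column $Q(\cdot,x')=G_{\Lambda_{k'}}(0)(\cdot,x')$, extended by zero. Then $\cH^{(j)}Q=1+J$, where
\[
J(\cdot,x')=\one_{\Lambda_{k'}^c}TQ(\cdot,x').
\]
We have $J(x,x')=0$ unless $|x-x'|>N_{k'}$. If $K_0$ is large, it follows that
\[
|J(x,x')|\le\one_{|x-x'|>K_0}\,e^{-\varrho_{s'}(x,x')-\frac12|x-x'|^{1/2}},\qquad|Q(x,x')|\le Ce^{|k|^{1/2}}e^{-\varrho_{s'}(x,x')-\frac12|x-x'|^{1/2}},
\]
and $|J|_{\varrho_{s'}}\le1/2$. Since $\varphi_{s'}$ is $1$-Lipschitz for $\varrho_{s'}$, the solution $u=Q(1+J)^{-1}g$ satisfies the stated bound. If $u$ is bounded and $\cH^{(j)}u=0$, then applying $Q^*$ gives $(1+J^*)u=0$, so $u=0$.
\end{proof}

Suppose now that all parameters under consideration satisfy the hypothesis of Lemma~\ref{hom}, and that $\|P\|_{r,s}\le\eps$. Let $R$ be the part of $P$ of degree at most $2$. Write $R^I(\theta)\cdot I$ and $R^{z\bar z}$ for its terms in $I$ and in $z\bar z$, and $\overline{R^I}$ for the mean of $R^I$.

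\begin{Lemma}\label{F}
For $0<\sigma<s/2$ there is a Hamiltonian $F$ of degree at most $2$, with $I$-term $F^I(\theta)\cdot I$, such that
\[
\{F,\cN\}=R-\widehat\cN,\qquad\widehat\cN=\overline{R^I}\cdot I+R^{z\bar z}+F^I\cdot\partial_\theta h_W,
\]
and $\|F\|_{r,s-\sigma}+\|\widehat\cN\|_{r,s-\sigma}\le e^{C/\sigma}\eps$.
\end{Lemma}

\begin{proof}
The terms of $F$ independent of $\zeta$ are found by dividing by $\omega\cdot k$. The bracket of $F^I\cdot I$ with $h_W$ is $-F^I\cdot\partial_\theta h_W$. This is a Hermitian form, and it is estimated by \eqref{conv}.

On terms of degree $j=1,2$ in $\bar z$ alone, the map $F\mapsto\{F,\cN\}$ acts on coefficients as $-\ii\cH^{(j)}$. We solve these equations by Lemma~\ref{hom}. For $j=2$ the solution is symmetric by uniqueness. The terms in $z$ alone are the complex conjugates. The bound follows from \eqref{coef} and $|k|^{1/2}\le\sigma|k|/6+C/\sigma$.

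For the Lipschitz constant, let $\mathrm d$ denote the difference between the values at $\xi$ and $\xi'$. Then
\[
\cH^{(j)}(\xi)\,\mathrm du=\mathrm dg-(\mathrm d\cH^{(j)})u(\xi').
\]
By \eqref{S} the right side is bounded by $e^{C/\sigma}r^{2-j}\eps|\xi-\xi'|e^{-\varphi_{s-\sigma/3}}$, and we apply Lemma~\ref{hom} again.
\end{proof}

\subsection{The new Hamiltonian}

Let $\Phi_F$ be the time one map of $F$. Then $(\cN+P)\circ\Phi_F=\cN_++P_+$, where $\cN_+=\cN+\widehat\cN$ and
\begin{equation}\label{Pplus}
P_+=P-R+\sum_{j\ge1}\ad_F^j\Big(\frac P{j!}+\frac{\widehat\cN-R}{(j+1)!}\Big).
\end{equation}
Although $\cN$ is unbounded, this computation is valid on the dense subspace where $\sum|n|^2\varpi_n|z_n|<\infty$. The flow of $F$ preserves that subspace, since its coefficients decay exponentially off the diagonal.

The Hamiltonian $\cN_+$ is again a normal form. If $e^{C/\sigma}\eps\le1$ with $C$ large enough, then \eqref{conv} and Lemma~\ref{cauchy} with $t=\eps^{1/3}$ give
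\begin{equation}\label{step}
|\omega_+-\omega|+|W_+-W|_{s-2\sigma}\le e^{C/\sigma}\eps,\qquad\|P_+\|_{\eps^{1/3}r,\,s-2\sigma}\le e^{C/\sigma}\eps^{4/3}.
\end{equation}
The first bound also holds for the Lipschitz constants.

\section{KAM iteration}

\subsection{Iteration lemma}

We return to the data $r,s,\eps$ of Theorem~\ref{KAM} and set
\begin{gather*}
\sigma_\nu=\frac s{40(\nu+1)^2},\qquad s_0=\frac s2,\qquad s_{\nu+1}=s_\nu-2\sigma_\nu>\frac{3s}8,\\
\eps_\nu=\eps^{(5/4)^\nu},\qquad r_0=r,\qquad r_{\nu+1}=\eps_\nu^{1/3}r_\nu,\qquad\gamma_\nu=\frac\gamma4(1+2^{-\nu}).
\end{gather*}
From here on $\eps_0$ denotes $\eps$ itself, which is assumed small. Start from $\cN_0+P_0=H$ on $\cO_0=\cO_\gamma$. Given $\cN_\nu+P_\nu$ on $\cO_\nu$, let $\cO_{\nu+1}$ be the compact set of $\xi\in\cO_\nu$ that are $\gamma_\nu$-non-resonant at every $k$ for $\cN_\nu$. On this set we perform the KAM step with $\sigma=\sigma_\nu$.

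\begin{Lemma}
For every $\nu$, the normal form $\cN_\nu$ satisfies \eqref{S} with width $s_\nu$, and $\|P_\nu\|_{r_\nu,s_\nu}\le\eps_\nu$. The set $\cO_\infty=\bigcap\cO_\nu$ satisfies $\meas(\cO_\gamma\setminus\cO_\infty)\le\eps^m/2$.
\end{Lemma}

\begin{proof}
For $\nu=0$ the first claims follow from (A1)--(A4) and \eqref{conv}. For small $\eps$ we have $e^{C/\sigma_\nu}\le\eps_\nu^{-1/12}$ for all $\nu$, and $\sum e^{C/\sigma_\nu}\eps_\nu=O(\eps)$. So they propagate by \eqref{step}. Also $|\omega_\nu-\xi|+\|W_\nu\|\le C\eps$.

For the measure, we show that \eqref{NR} at step $\nu$ is automatic when $|k|\le\max(K^{1/2},\nu)$.

Let $|k|\le K^{1/2}$, and let $t$ be the maximum of $\la k'\ra$ on $\Lambda_k$. Then $t\le\min(K,N_k^2)$. Since $\xi\in\cO_\gamma$, the restriction to $\Lambda_k$ of the operator built from $\xi$ and $A$ has no spectrum in $(-\gamma t^{-\tau},\gamma t^{-\tau})$. It differs from $\cH^{(j)}_{\Lambda_k}$ by at most $C\eps t\le\gamma t^{-\tau}/2$. As $\tau_1\ge2\tau$, this gives the second condition in \eqref{NR}. The first is obtained in the same way.

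Let $|k|\le\nu$, with $\nu\ge1$. Between steps $\nu-1$ and $\nu$ the quantities in \eqref{NR} change by at most
\[
C(\nu+K_0)\eps_{\nu-1}^{1/2}\le(\gamma_{\nu-1}-\gamma_\nu)(\nu+K_0)^{-\tau_1}.
\]
So the condition is inherited from the previous step.

Thus a given $k$ removes parameters only if $|k|>K^{1/2}$, and only at the steps $\nu<|k|$. By Lemma~\ref{meas}, at each such step at most $C|k|^{b+d}$ eigenvalues are involved, and the measure removed is at most $C|k|^{b+d-\tau_1}$. The total is at most
\[
C\sum_{|k|>K^{1/2}}|k|^{1+b+d-\tau_1}\le C\eps^{m+1}.\qedhere
\]
\end{proof}

\subsection{Convergence}

The Hamiltonians $F_\nu,R_\nu,\widehat\cN_\nu$ have degree at most $2$. By Lemma~\ref{cauchy}(ii) their bounds hold, up to a constant, with $r$ in place of $r_\nu$. Put $r'_\nu=\frac r2(1+\frac1{\nu+1})$. Then $\Phi_{F_\nu}$ maps $\cD(r'_{\nu+1},s_{\nu+1})$ into $\cD(r'_\nu,s_\nu)$. It differs from the identity by at most $e^{C/\sigma_\nu}\eps_\nu$, together with its derivative and its Lipschitz constant in $\xi$. Hence, for $\xi\in\cO_\infty$, the compositions $\Phi_{F_0}\circ\cdots\circ\Phi_{F_\nu}$ converge on $\cD(r/2,s/4)$ to an analytic symplectic map $\Phi$, which is $O(\eps)$-close to the identity.

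By \eqref{Pplus} and Lemma~\ref{cauchy}(i),
\[
\|P_{\nu+1}-P_\nu\|_{r'_{\nu+1},s_{\nu+1}}\le e^{C/\sigma_\nu}\eps_\nu\big(1+\|P_\nu\|_{r'_\nu,s_\nu}\big).
\]
So $P_\nu$ converges on $\cD(r/2,s/4)$, and the part of degree at most $2$ of the limit is $\lim R_\nu=0$. By \eqref{step} the normal forms converge too. Their limit satisfies \eqref{S} with width $s/4$, and $|\omega\cdot k|\ge\frac\gamma4\la k\ra^{-\tau_1}$ for $k\neq0$. This proves Theorem~\ref{KAM}(i) on $\cO_\infty$.

\section{Reducibility}

We prove Theorem~\ref{KAM}(ii) for almost every $\xi\in\cO_\infty$. It then suffices to take for $\cC$ a compact set of such parameters of almost the same measure.

Let $\cH=\cH^{(1)}=D+T$ be the Floquet operator of the limit normal form, and put $s'=s/4$. Proposition~\ref{green} applies with $\varrho=s'|x-x'|$. In this section $C$ may depend on $\xi$, while $c$ and $c_1$ depend only on $s$ and $b$.

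\subsection{Pure point spectrum}

Apply Lemma~\ref{meas} with $t$ a small multiple of $|k|^{-b-1}(ii')^{-2}$, and sum over $k,i,i'$. For almost every $\xi\in\cO_\infty$ we obtain $c_\xi>0$ such that
\begin{equation}\label{sep}
|\omega\cdot k+E_i-E_{i'}|\ge c_\xi|k|^{-b-1}(ii')^{-2}
\end{equation}
for all large $|k|$ and all $i,i'$. We fix such a $\xi$.

\begin{Lemma}\label{two}
Let $\cH\psi=E\psi$ with $\psi$ polynomially bounded, and let $|k|\ge C\log^q(2+|E|)$. Then the inequality
\begin{equation}\label{dich}
|\psi(x)|\le\sup_{|x'-x|>N_k}e^{-s'|x-x'|/2}|\psi(x')|
\end{equation}
holds for all $x\in\{0\}\times Z$, or else for all $x\in\{k\}\times Z$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{meas}, the eigenvalues on $\Lambda_k$ or $\Lambda_k-k$ within distance $1$ of $E$ have index at most $(\la E\ra|k|)^C$. By \eqref{sep}, one of these two boxes, say $\Lambda$, has $\|G_\Lambda(E)\|\le(\la E\ra|k|)^C$. Proposition~\ref{green} and the lower bound on $|k|$ give $|G_\Lambda(E)|_w|T|_w\le e^{s'N_k/2}$. We evaluate the identity $\one_\Lambda\psi=-G_\Lambda(E)T\one_{\Lambda^c}\psi$ at the sites above the center of the box.
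\end{proof}

We use the generalized eigenfunction expansion (see \cite{vDK}): for almost every $E$ with respect to the spectral measure, $\cH\psi=E\psi$ has a nonzero polynomially bounded solution. Such solutions are given by the densities of the spectral measures $\mathfrak m_{xx'}$ with respect to $\sum_x\la x\ra^{-2(b+d)}\mathfrak m_{xx}$.

Take such a solution. After a translation in $k$, which changes $E$ by an element of $\omega\cdot\Z^b$, we have $\psi(0,n_0)\ne0$ for some $n_0$. For large $|k|$, \eqref{dich} fails at $(0,n_0)$, so it holds on $\{k\}\times Z$. Hence $|\psi(k,n)|\le C\la n\ra^pe^{-c|k|}$ for some $p$. Each use of the equation $|n|^2\psi=(E-\omega\cdot k-T)\psi$ lowers $p$ by $2$, at the cost of a factor $\la k\ra$. So $\psi$ is an eigenfunction in $\ell^2$. There are only countably many eigenvalues, and therefore $\cH$ has pure point spectrum.

\subsection{The reducing transformation}

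Translation by $k\ne0$ maps the eigenspace of $E$ onto the different eigenspace of $E+\omega\cdot k$. Choose one eigenspace in each class modulo $\omega\cdot\Z^b$, and an orthonormal basis in it. We obtain eigenfunctions $\psi_\alpha$, $\alpha\in\A$, whose translates form an orthonormal basis of $\ell^2(\Z^b\times Z)$.

Translate each $\psi_\alpha$ so that its modulus is maximal at a site $(0,n_\alpha)$, and call its eigenvalue $\mu_\alpha$. The equation at that site gives $\mu_\alpha=|n_\alpha|^2+O(1)$. Inequality \eqref{dich} fails there, so Lemma~\ref{two} gives
\begin{equation}\label{kdecay}
|\psi_\alpha(k,n)|\le e^{-c|k|}\qquad\text{for }|k|\ge C\log^q(2+|n_\alpha|).
\end{equation}
Let $Z_i=\{n\in Z:i\le|n|<i+1\}$ and $\A_j=\{\alpha:n_\alpha\in Z_j\}$. Let $\widehat U_{ij}(k)$ be the matrix $(\psi_\alpha(k,n))$ with $n\in Z_i$, $\alpha\in\A_j$. Put $K_j=C_1\log^q(2+j)$, with $C_1$ large.

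\begin{Lemma}\label{blocks}
We have
\begin{align}
\|\widehat U_{ij}(k)\|&\le C(\la i\ra\la j\ra)^Ce^{-c|k|}&&\text{if }|k|\ge K_j,\label{Ua}\\
\|\widehat U_{ij}(k)\|&\le C\la j\ra^{-1}e^{-s'|i-j|/3}&&\text{if }|k|\le K_j+|i-j|\text{ and }|i-j|\ge C.\label{Ub}
\end{align}
The constants in \eqref{Ua} do not depend on $C_1$.
\end{Lemma}

\begin{proof}
Let $\Psi$ be the isometry with columns $\psi_\alpha$, $\alpha\in\A_j$, and let $\mu=\diag(\mu_\alpha)$. Put $\hat\jmath=j+j_0$, with $j_0$ a large constant, so that $\|\mu-j^2\|\le2\hat\jmath$. Let $Y=\{x:|D(x)-j^2|<4\hat\jmath\}$, and let $\chi=s'\min(\dist(\cdot,Y),M)$ for some $M>0$. From
\[
(D-j^2)\Psi=\Psi(\mu-j^2)-T\Psi
\]
we see that the number $X=\|e^\chi\one_{Y^c}\Psi\|$ satisfies $4\hat\jmath X\le2\hat\jmath X+C(1+X)$. Letting $M\to\infty$,
\begin{equation}\label{agmon}
\|e^{s'\dist(\cdot,Y)}\one_{Y^c}\Psi\|\le C/\hat\jmath\le1/2 .
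\end{equation}

By \eqref{agmon} and \eqref{kdecay}, each column of $\Psi$ has at least half of its mass in $Y\cap\{|k|\le C\hat\jmath\}$. This set has at most $C\hat\jmath^{\,b+d}$ sites, so Bessel's inequality gives $\#\A_j\le C\hat\jmath^{\,b+d}$. Now \eqref{Ua} follows from \eqref{kdecay}, by bounding the Hilbert--Schmidt norm.

For \eqref{Ub}, let $n\in Z_i$ and $|k|\le K_j+|i-j|$. Suppose $(k',n')\in Y$ is at distance $t$ from $(k,n)$. Then
\[
\big||n'|-j\big|\,(|n'|+j)\le4\hat\jmath+C_0(K_j+|i-j|+t).
\]
Whether or not $|n'|+j\ge2C_0$, this implies $\big||n'|-j\big|\le C+(|i-j|+t)/2$. Since $|i-j|\le1+t+\big||n'|-j\big|$, we get $t\ge|i-j|/3-C$. So \eqref{Ub} follows from \eqref{agmon}.
\end{proof}

By Lemma~\ref{blocks}, each $\psi_\alpha$ decays exponentially in $(k,n)$. Let $U(\theta)$ be the matrix with the analytic columns $\psi_\alpha(\theta)=\sum_k\psi_\alpha(k,\cdot)e^{-\ii k\cdot\theta}$. The orthonormality of all translates says that these columns are orthonormal for every real $\theta$. In particular the blocks $U_{ij}(\theta)$ have norm at most $1$.

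For large $|i-j|$ we sum \eqref{Ub} over the at most $C\la j\ra\la i-j\ra^b$ admissible values of $k$, and \eqref{Ua} over the others. If $C_1$ is large, we obtain
\begin{equation}\label{Uij}
\|U_{ij}(\theta)\|\le Ce^{-c_1|i-j|}\qquad\text{for all }i,j,\theta .
\end{equation}
For each $n$, the function $\sum_\alpha|\psi_\alpha(\theta,n)|^2$ is continuous by \eqref{Uij}. It is at most $1$ by Bessel's inequality, and has mean $1$ by completeness of the translates. So it equals $1$, and $U(\theta)$ is unitary. The eigenvalue equation says that $e^{\ii\mu_\alpha t}\psi_\alpha(\theta+\omega t)$ solves the normal equation. This proves (a) of Definition~\ref{red}.

By \eqref{Uij}, $U(\theta)$ and $U(\theta)^*$ are uniformly bounded on $h^{p,\beta}$ for $|\beta|\le\beta_0=c_1/4$. The bound \eqref{Uij} also holds for the Fourier coefficients $\widehat U_{ij}(k)$. We use it as it stands when $|k|<K_j$, and take its geometric mean with \eqref{Ua} when $|k|\ge K_j$. For all $p'<p$ and all $M$ this gives
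\[
\la j\ra^{p'-p}\|\widehat U_{ij}(k)\|\le C_{M,p-p'}\la k\ra^{-M}e^{-c_1|i-j|/3}.
\]
The smoothness statement in (b) follows, and Theorem~\ref{KAM} is proved.\qed

\appendix
\section{Proof of Propositions \ref{generic} and \ref{sharp}}

\subsection{Proposition \ref{generic}}

Arguments of this type appear in \cite{KK,BB20}. For $J\ge\max S$ let $\cV_J\subset\cV$ be the open set where $\lambda_1<\dots<\lambda_{J+1}$. On it $\lambda_j$ and $\phi_j^2$ are analytic in $V$ for $j\le J$, and the gradient of $\lambda_j$ is $\phi_j^2$.

\emph{Step 1: $\cV_J$ is dense and connected.} Suppose $V_*$ has a multiple eigenvalue, with real orthonormal eigenfunctions $\chi_1,\chi_2,\dots$. For $V$ near $V_*$, the nearby eigenvalues are those of a real symmetric matrix $M(V)$, analytic in $V$, whose entries have gradients $\chi_i\chi_j$ at $V_*$. The multiplicity is preserved only if $M_{12}=M_{11}-M_{22}=0$. These two equations are independent. Indeed, a nontrivial combination of $\chi_1\chi_2$ and $\chi_1^2-\chi_2^2$ is a product of two nonzero analytic functions.

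As $\cV$ is separable, the complement of $\cV_J$ is therefore covered by countably many submanifolds $\Sigma$ of codimension $2$. Given $V',V''\in\cV$, the map $(V,t)\mapsto V-(1-t)V'-tV''$ from $\Sigma\times\R$ to $\cV$ is Fredholm of index $-1$. By the Sard--Smale theorem \cite{Sm} its range is meager. So arbitrarily small translates of the segment $[V',V'']$ lie in $\cV_J$, which proves the claim.

\emph{Step 2: an example.} Take $J$ disjoint closed balls on which $a$ does not vanish, with distinct and nearly equal radii. The first $J$ Dirichlet eigenvalues of their union are simple, and the eigenfunctions are the ground states of the single balls. Let $V$ be $t$ times the distance to the union, and let $t\to\infty$. By monotone convergence of the quadratic forms, the eigenvalues converge to the Dirichlet ones, and $\phi_1,\dots,\phi_J$ converge in $L^2$ to the ground states, up to sign. They are bounded in $L^\infty$, since $|\phi_j|\le e^{\lambda_j}e^\Delta|\phi_j|$. So $\cB$ and the Gram matrix of $\phi_1^2,\dots,\phi_J^2$ tend to invertible diagonal matrices.

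Fix $t$ large and approximate $V$ uniformly by a trigonometric polynomial. We obtain a point of $\cV_J$ where both determinants are nonzero. By Step~1 and analyticity, they are nonzero on an open dense subset of $\cV$. In particular, each nontrivial linear combination of $\lambda_1,\dots,\lambda_J$ is nonzero on an open dense set.

\emph{Step 3: condition {\rm(M)}.} Let $V_*$ belong to the open dense set of Step~2 for $J=\max S$. Choose trigonometric polynomials $V_i$ with $\int V_i\phi_j^2=\delta_{ij}$ for $i,j\in S$, and put $L=\sum\|V_i\|_\infty$. For $V$ near $V_*$ and $t$ small, consider $V+\sum t_iV_i$. All its eigenvalues are $L$-Lipschitz in $t$, and $\omega^0-t$ is $\frac14$-Lipschitz.

For $|k|\ge8L$, the function $\omega^0\cdot k+\Omega\cdot l$ increases at rate at least $|k|/2$ in the direction of $k$. It can be small for at most $C|k|^d$ values of $l$. So for $\tau>b+d$ and almost every $t$, the inequalities (M) with $|k|\ge8L$ hold for some $\gamma>0$.

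For $|k|<8L$, only finitely many pairs $(k,l)$ can give a value of modulus less than $1$, uniformly near $V_*$. By Step~2, applied with a larger $J$, none of these combinations vanishes for $V$ in an open dense subset of a neighborhood of $V_*$. This persists for small $t$. The union of these subsets over $V_*$ is the required set.\qed

\subsection{Proposition \ref{sharp}}

For $n\in\cL$ put $u=e^{\ii n\cdot x}g(t,\theta+\omega t+e\cdot x)$, with $g(t,y)$ of period $2\pi$ in $y$. Up to a phase, the equation becomes
\[
g_t=\ii\mathcal M_{\beta_n}g,\qquad\mathcal M_\beta=-|e|^2\partial_y^2-\ii\beta\partial_y+2\eps\cos y,\qquad\beta_n=2n\cdot e-\omega .
\]
By Ince's theorem \cite[Chapter~7]{MW}, all periodic eigenvalues of the Mathieu operator $\mathcal M_0$ are simple. For large $l$ it has eigenfunctions $\cos ly+o(1)$ and $\sin ly+o(1)$, with different eigenvalues. At a suitable time $t_l$ their relative phase is $-1$. So the matrix element of $e^{\ii t_l\mathcal M_0}$ between $e^{\ii ly}$ and $e^{-\ii ly}$ has modulus at least $3/4$. This matrix element is continuous in $\beta$, and the $\beta_n$ accumulate at $0$. Hence for some $n$ it has modulus at least $1/2$ at $\beta=\beta_n$.

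It follows that the matrix element of $\mathcal S(t_l,\theta)$ between $e^{\ii(n+le)\cdot x}$ and $e^{\ii(n-le)\cdot x}$ is $c_le^{-2\ii l\theta}$, with $|c_l|\ge1/2$. Thus
\[
\|\mathcal S(t_l,0)-\mathcal S(t_l,\pi/2l)\|\ge1\qquad\text{for all large }l .
\]
On the other hand, suppose $\mathcal S(t,\theta)=U(\theta+\omega t)\mathcal S_0(t)U(\theta)^{-1}$ with $U$ norm continuous. Then $\mathcal S_0(t)$ is bounded uniformly in $t$, because $\mathcal S$ is unitary. So $\mathcal S(t,\theta)$ is continuous in $\theta$ uniformly in $t$, a contradiction.\qed

\end{document}
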